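\documentclass[10pt]{amsproc}
\usepackage{amsmath,amsthm,amsfonts,amssymb}
\newcommand{\XT}{\tilde{X}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Spec}{Spec}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem*{step1}{Step 1}
\newtheorem*{step2}{Step 2}
\newtheorem*{step3}{Step 3}
\newtheorem*{question}{Question}

\begin{document}

\title{The Chow Motive of a Modular Non-Rigid Calabi-Yau Threefold}
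\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Lee showed that the middle cohomology of a resolved Horrocks-Mumford quintic contains, up to semisimplification, the Galois representation of the newform of weight 4 and level 5. We determine the whole Chow motive of this threefold over $\QQ$. The modular piece comes from an explicit correspondence with a Kuga-Sato threefold. Using a family of K3 surfaces, we prove that it has rank two modulo rational equivalence. The motive of Lee's threefold is therefore finite-dimensional in the sense of Kimura and O'Sullivan, although it is not of abelian type.
\end{abstract}
\maketitle

\section{Introduction}

This paper concerns algebraic cycles on the threefold $\XT$ of Lee \cite{Lee}, a resolution of a Horrocks-Mumford quintic defined over $\QQ$. Lee's main theorem says that the semisimplification of $H^3(\XT,\QQ_l)$ is a sum of two pieces. One is the Galois representation of the newform
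\[
f=\eta(z)^4\eta(5z)^4
\]
of weight 4 and level 5. The other is $H^1(E,\QQ_l)(-1)$, where $E$ is a pair of conjugate elliptic curves. The proof compares traces of Frobenius.

Modularity in this sense is now known much more widely. It holds for all rigid Calabi-Yau threefolds over $\QQ$ \cite{GY}, and for many threefolds containing elliptic ruled surfaces \cite{HV}; see \cite{Lee2} for a survey. Two conjectures on algebraic cycles ask for more. The Tate conjecture predicts that Lee's isomorphism comes from a correspondence with the Kuga-Sato threefold $Y$ of $\Gamma_1(5)$. A model for such a result is the work of Hulek, Spandaw, van Geemen and van Straten \cite{HSGS} in level 6. The finite-dimensionality conjecture of Kimura and O'Sullivan \cite{Ki}, \cite{AK} then predicts that the resulting decomposition holds modulo rational equivalence. The standard examples for the second conjecture, which are listed in \cite{BLP}, are all of abelian type: they lie in the tensor category generated by curves.

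We prove both predictions for $\XT$. Let $V$ be Scholl's motive of $f$, which is a summand of $h(Y)$, and let $\LL$ be the Lefschetz motive. Our main result, Theorem \ref{main}, gives isomorphisms of Chow motives over $\QQ$
\begin{gather*}
h(\XT)\cong \mathbf{1}\oplus (A\otimes\LL)\oplus V\oplus (h^1(E)\otimes\LL)\oplus (A\otimes\LL^2)\oplus\LL^3,\\
\Sym^2V\cong\LL^3,\qquad \Sym^3V=0,
\end{gather*}
with an explicit Artin motive $A$. Thus $h(\XT)$ is finite-dimensional, and we show that it is not of abelian type. Passing to cohomology gives Lee's theorem without semisimplification, together with his Conjecture 5.1 on $H^2$. Passing to cycles gives Voisin's conjecture on zero-cycles for $\XT$, and the conjectures of Beilinson and Parshin for its good reductions.

Most of the work goes into $\Sym^2V$. We use a product formula for solutions of Heun's equation, due to Kontsevich \cite{Ko} and, as a series identity, to Wan and Zudilin \cite{WZ}; see also \cite{GMRS}. By a theorem of Mukai, the formula comes from a correspondence between products of elliptic curves and certain K3 surfaces. Hypergeometric product formulas were explained by surfaces of this kind in \cite{CDM}. Our K3 surfaces are indexed by lines in a plane, an arrangement suggested by the Radon transform in Drinfeld's work \cite{Dr}. Because two points determine a line, the relative symmetric square of the family has very few cycles. This bounds the Chow groups of $\Sym^2V$.

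Section 2 collects the facts about motives that we need. In section 3 we define $V$ and construct the K3 surfaces, and in section 4 we compute $\Sym^2V$. Section 5 gives the correspondence between $Y$ and $\XT$. In section 6 we prove the main theorem and its consequences.

\section{Chow motives}

\subsection{Finite-dimensional motives}

Chow groups have rational coefficients, and $\CH(Z)$ denotes their sum over all dimensions. Extension of the base field is injective on these groups. Motives are contravariant. The motive $\Sym^nN$ is cut out of $N^{\otimes n}$ by the average of the permutations, so it realizes to an exterior power when $N$ has only odd cohomology. A motive is \emph{finite-dimensional} if it is a sum $N_+\oplus N_-$ with $\wedge^nN_+=\Sym^nN_-=0$ for some $n$. We use three known results.

\begin{itemize}
\item[(F1)] Finite-dimensional motives are stable under sums, summands, tensor products and duals. They include Artin motives and the motives of curves and abelian varieties. A homologically trivial endomorphism of such a motive is nilpotent. Hence the motive is zero if its cohomology is zero, and an endomorphism is invertible if it is invertible on cohomology \cite{Ki}.

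\item[(F2)] A motive $N$ over $\CC$ with $\dim_\QQ\CH(N)<\infty$ is a sum of powers of $\LL$ \cite{Ki2}.

\item[(F3)] Let $\mathcal{J}\to B$ be an abelian scheme over a smooth connected quasi-projective complex variety. Its relative motive is finite-dimensional, and $\Sym^2h^1(\mathcal{J}/B)\cong\LL$ if the fibres are elliptic curves \cite{DM}, \cite{Ku}. By \cite[Proposition 9.1.14]{AK}, the endomorphisms of $h(\mathcal{J}/B)$ that vanish on the cohomology of a fibre form a nilpotent ideal.
\end{itemize}

The next lemma is a standard application of the method of Bloch and Srinivas \cite{BS}.

\begin{lem}\label{BS}
Let $T$ be a smooth connected projective complex threefold, $N$ a finite-dimensional motive, and $\gamma:N\to h(T)$ a morphism mapping $\CH^3(N)$ onto $\CH_0(T)$. Then $h(T)$ is finite-dimensional, and the image of $\gamma$ in complex cohomology contains $H^{3,0}(T)$.
\end{lem}

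\begin{proof}
Choose a finitely generated field of definition $k$ and embed $k(T)$ in $\CC$ over $k$. The generic point of $T$ lies in the image of $\gamma$ over $\CC$. By specializing and taking a norm, it does so over $k(T)$. Spreading out gives
\[
1=\gamma\gamma'+\zeta,
\]
where $\gamma':h(T)\to N$, and $\zeta$ is supported on $H\times T$ for a divisor $H$. Let $\tilde H$ be a resolution of $H$. Then $\zeta$ factors through $h(\tilde H)$, so it kills $H^{3,0}(T)$. This proves the second assertion.

The transpose $\zeta^t$ factors through $h(\tilde H)\otimes\LL$. Modulo morphisms that factor through a finite-dimensional motive, we have $1\equiv\zeta\equiv\zeta^t$, and so $1\equiv\zeta^t\zeta$. The last composite passes through a morphism $h(\tilde H)\to h(\tilde H)\otimes\LL$, which is a divisor class on $\tilde H\times\tilde H$. On each component, such a class is a sum of pullbacks from the two factors and from the product of their Albanese varieties. These terms factor through twists of motives of points and abelian varieties. Hence $1\equiv0$, and $h(T)$ is a summand of a finite-dimensional motive.
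\end{proof}

\subsection{Correspondences over a base}\label{relative}

Let $T_1,T_2$ be smooth varieties with projective morphisms to a quasi-projective variety $P$. The morphisms need not be smooth. A class $\alpha\in\CH(T_1\times_PT_2)$ defines, for every $P$-scheme $Z$ of finite type, a map
\[
\CH(T_1\times_PZ)\longrightarrow\CH(T_2\times_PZ),\qquad
\zeta\longmapsto {\rm pr}_*\,\delta^!(\alpha\times\zeta).
\]
Here $\delta^!$ is the refined Gysin map of the diagonal of $T_1$, and ${\rm pr}$ is the proper projection from $T_1\times_PT_2\times_PZ$. The same formula defines the composition of correspondences over $P$ \cite{CH}.

Refined Gysin maps commute with each other and with proper pushforward \cite[Theorems 6.2 and 6.4]{Fu}. So this action respects composition, and the actions on the two factors of a fibre product commute. We obtain a map
\[
\alpha\otimes\alpha:\CH(T_1\times_PT_1)\longrightarrow\CH(T_2\times_PT_2)
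\]
which respects composition in $\alpha$ and commutes with exchanging the factors.

\section{The Kuga-Sato threefold}

\subsection{Definition of $V$}\label{defV}

In this section and the next we work over $\CC$. Let $\pi:\cE\to\PP^1$ be a relatively minimal rational elliptic surface with a section and exactly four singular fibres, all multiplicative. We assume that a finite group of sections acts transitively on the components of each fibre. Among Beauville's surfaces \cite{Be}, this holds for the fibre types $(3,3,3,3)$, $(4,4,2,2)$, $(5,5,1,1)$ and $(6,3,2,1)$. Only the third is needed for $\XT$.

Call the four singular values \emph{cusps}, and let $U$ be their complement. A subscript $U$ denotes restriction over $U$. Let $Y$ be the blowup of the nodes of $\cE\times_{\PP^1}\cE$. The translations and the inversion in each factor, together with the exchange $\rho$ of the factors, generate a finite group acting on $Y$. Let $\chi$ be the character that is $1$ on translations and $-1$ on $\rho$ and on both inversions. Let $\eps$ be the projector attached to $\chi$. Following Scholl \cite{Sc}, put
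\[
V=(Y,\eps).
\]

\begin{lem}\label{basic}
The motive $V$ has the following properties.
\begin{enumerate}
\item Restriction $\CH(V\otimes V)\to\CH(Y_U\times Y_U)$ is injective.
\item $H^*(V)=H^3(V)=H^1(\PP^1,j_*\Sym^2R^1\pi_*\QQ)$, where $j:U\to\PP^1$ is the inclusion. This space has dimension $2$.
\item $\CH_0(Y)$ is spanned by $\CH^3(V)$ and the class of one point.
\end{enumerate}
\end{lem}

\begin{proof}
Let $\partial Y$ be the normalization of $Y-Y_U$. Up to translation it has two kinds of components. The first lies over the square of an identity component. It is $\PP^1\times\PP^1$ blown up in four points. Its ruling classes are fixed by the inversions, and each exceptional curve is conjugate under them to one fixed by $\rho$. The second is the exceptional quadric over a node $uv=u'v'$ on the diagonal. Here $\rho$ preserves the line $u=u'=0$, and hence both rulings.

Thus $\CH(\partial Y)$ is spanned by classes that are each fixed by an element on which $\chi=-1$. Since $h(\partial Y)$ is a sum of powers of $\LL$, the motive $(\partial Y,\eps)$ is zero. The localization sequence now gives (1).

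It also follows that $H^*(V)$ is the lowest weight part of
\[
\eps H^*(Y_U)=H^{*-2}(U,\Sym^2R^1\pi_*\QQ).
\]
This is the group in (2). The local system is irreducible of rank 3, with one line of invariants at each cusp. So the dimension is $4\cdot2-2\cdot3=2$.

For (3), it suffices to treat a point $(p,q)$ of a smooth fibre. Write
\[
[(p,q)]=([p]-[0])\times([q]-[0])+[(p,0)]+[(0,q)]-[(0,0)].
\]
The last three points lie on two fixed rational surfaces that meet, so they all have the same class. The first term is fixed by torsion translations and negated by each inversion. It is negated by $\rho$ as well, because $\Sym^2h^1(\cE_t)\cong\LL$ has no classes of codimension 2. Hence it is fixed by $\eps$.
\end{proof}

\subsection{A product formula}

Choose the coordinate $t$ so that the cusps are $0$, $\infty$ and the roots of $g(t)=1-at+ct^2$. Put $q(t)=tg(t)$. The Hodge bundle of $\cE$ has degree 1; let $\omega$ be a section vanishing at $\infty$. The Picard-Fuchs equation of $\omega$ has exponents $(0,0)$ at the finite cusps and $(1,1)$ at $\infty$. Fuchs' relation leaves no room for apparent singularities, so the operator is
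\[
\Theta_t=\partial_t\,q(t)\,\partial_t+ct-b
\]
for some constant $b$. Let $\Phi(t)$ be the period over the vanishing cycle at $0$, and scale $\omega$ so that $\Phi(0)=1$. It spans the solutions that are holomorphic at $0$.

Write $e_1,e_2,e_3$ for the elementary symmetric functions of $x,y,z$, and put
\[
\Delta=(x+y-z-cxyz)^2-4xy\,g(z)=(e_1-ce_3)^2-4e_2+4ae_3.
\]
The following formula is that of \cite{Ko} and \cite{WZ}. We recall the proof from \cite{GMRS} in our coordinates.

\begin{lem}\label{product}
Let $r>0$ be small and $|x|,|y|\ll r$. Taking the branch of $\sqrt\Delta$ close to $z$, we have
\[
\frac1{2\pi i}\oint_{|z|=r}\frac{\Phi(z)\,dz}{\sqrt\Delta}=\Phi(x)\Phi(y).
\]
\end{lem}

\begin{proof}
As a quadratic in $x$, the polynomial $\Delta$ has discriminant $16q(y)q(z)$. Differentiating gives
\[
(\Theta_x+b)\Delta^{-1/2}=12\,q(x)q(y)q(z)\,\Delta^{-5/2}+J\Delta^{-3/2},
\]
where
\[
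J=e_1-2ae_2+ce_1e_2+(4a^2-7c)e_3-2ac\,e_1e_3+c^2e_2e_3.
\]
This is symmetric, so $\Theta_x$, $\Theta_y$ and $\Theta_z$ agree on $\Delta^{-1/2}$. Since $\Theta_z$ is formally self-adjoint, the integral is killed by $\Theta_x$ and $\Theta_y$. It is holomorphic at $(0,0)$ with value 1, and the formula follows.
\end{proof}

\subsection{A family of K3 surfaces}

Consider the pencil of plane conics
\[
\xi_0\xi_2-\xi_1^2=z\,\xi_1(\xi_0-a\xi_1+c\xi_2).
\]
Its base points are the four points $(1:t:t^2)$ with $t$ a cusp. Let $\Pi\subset\PP^2$ be their complement, so that we have a morphism $z:\Pi\to\PP^1$. With
\[
u=\xi_0/\xi_1-cz,\qquad v=\xi_2/\xi_1-z,
\]
the equation becomes $uv=g(z)$. Thus the three singular conics lie over cusps. The threefold $\Pi\times_{\PP^1}\cE$ has only nodes. Let $R$ be its blowup at the nodes, and $\xi:R\to\Pi$ the projection.

Put $P=\Sym^2U$. To $D=\{x,y\}\in P$ we attach the line
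\[
\ell_D:\quad xy\,\xi_0-(x+y)\xi_1+\xi_2=0.
\]
This identifies $P$ with an open subset of the dual plane. The line meets the conic $\xi_0\xi_2=\xi_1^2$ only at $(1:x:x^2)$ and $(1:y:y^2)$, so it lies in $\Pi$. Define
\[
\cK=\{(D,r)\in P\times R:\ \xi(r)\in\ell_D\}.
\]
This fourfold is projective over $P$. It is smooth, being open in a $\PP^1$-bundle over $R$.

On $\ell_D$ we have $xyu+v=x+y-z-cxyz$. Hence the function $w=v-xyu$ satisfies $w^2=\Delta$. For general $D$, the map $z:\ell_D\to\PP^1$ is therefore a double cover branched at two points of $U$. The fibre $\cK_D=\ell_D\times_{\PP^1}\cE$ is then a K3 surface with holomorphic form
\[
\Omega=\frac{dz}{2\pi i\,w}\wedge\omega.
\]
This form does not depend on the ordering of $x$ and $y$.

We compare $\cK$ with the smooth fourfold $\cA=\cE_U\times\cE_U$, which is projective over $P$ by way of $U\times U$. The inversions $\iota_1,\iota_2$ and the exchange $s$ of the two factors are automorphisms of $\cA$ over $P$. Put
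\[
e=\tfrac18(1-\iota_1)(1-\iota_2)(1-s).
\]

\begin{prop}\label{summand}
There are correspondences $\alpha\in\CH_4(\cA\times_P\cK)$ and $\beta\in\CH_4(\cK\times_P\cA)$ with $\beta\circ\alpha=e$.
\end{prop}

\begin{proof}
Let $P'\subset P$ be a dense open set, disjoint from the diagonal, over which $\cK$ is a smooth family of K3 surfaces as above. Each has eight singular fibres with 24 components in all. These components and the zero section span a lattice of rank 18. Its orthogonal complement is a rational variation of Hodge structure $\TT$ of rank 4 on $P'$.

The fibre $\cA_D$ is the disjoint union of $\cE_x\times\cE_y$ and $\cE_y\times\cE_x$. The projector $e$ cuts out of its cohomology a variation $\TT'$ with fibre $H^1(\cE_x)\otimes H^1(\cE_y)$. It is absolutely irreducible, since the monodromy of $\cE$ is Zariski dense in $SL_2$. The form $\Omega'={\rm pr}_1^*\omega\wedge{\rm pr}_2^*\omega$ is fixed by $e$ and spans the $(2,0)$ part of $\TT'$.

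\begin{step1}
There is an isomorphism of variations $\theta:\TT'\to\TT$ that multiplies the intersection form by a positive rational number $m$.
\end{step1}

Pairing with $\Omega$ and $\Omega'$ maps the duals of $\TT$ and $\TT'$ onto two $\QQ$-local systems of holomorphic functions on $P'$. Take $x,y$ near 0 and lift the circle $|z|=r$ to $\ell_D$. Moving the vanishing cycle along the lift gives a torus in $\cK_D$. By Lemma \ref{product}, its period is $\pm\Phi(x)\Phi(y)$, which is also a period of $\Omega'$.

The two local systems of functions thus have nonzero intersection. The second is irreducible of rank 4, and the first has rank at most 4, so they coincide. This gives an isomorphism of local systems $\theta$ with $\theta(\Omega')=\Omega$. By Schur's lemma it multiplies the intersection form by a rational number $m$. Comparing $\Omega\cdot\overline\Omega$ with $\Omega'\cdot\overline{\Omega'}$ shows that $m>0$. Finally, $\theta$ preserves $F^2$, and hence also $F^1=(F^2)^\perp$.

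\begin{step2}
The map $\theta$ is induced by a correspondence $\alpha$ with $\alpha e=\alpha$.
\end{step2}

For very general $D$, the spaces $\TT'_D$ and $\TT_D$ are the rational transcendental lattices of $\cE_x\times\cE_y$ and $\cK_D$. Replacing $\cE_x$ by an isogenous curve $C$ rescales the form on the first space by any positive integer we wish. For suitable $C$, a rational multiple of $\theta_D$ becomes a Hodge isometry from the transcendental part of the Kummer surface of $C\times\cE_y$ to $\TT_D$.

Mukai proved that a Hodge isometry between the rational transcendental lattices of projective K3 surfaces of Picard number at least 11 is algebraic \cite[Corollary 1.10]{Mu}. Hence $\theta_D$ is algebraic. The relative Hilbert scheme has countably many components, so $\theta$ is represented by a family of cycles over a finite cover of a dense open subset of $P'$. Push this family forward and divide by the degree of the cover. Taking the closure and composing with $e$ gives $\alpha$.

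\begin{step3}
The correspondence $\nu=e-m^{-1}\alpha^t\alpha$ is nilpotent over all of $P$.
\end{step3}

As a set, $\cA\times_P\cA$ is the union of
\begin{equation}\label{Z}
Z_1=\cA\times_{U\times U}\cA\qquad\text{and}\qquad Z_2=(1\times s)Z_1.
\end{equation}
So $\nu=\nu_1+\nu_2s$, where $\nu_1,\nu_2\in\CH_4(Z_1)$ are endomorphisms of the motive of the abelian scheme $\cA\to U\times U$. For general $D$, the action of $\nu$ on $H^*(\cA_D)$ is zero. The first term preserves the two components of $\cA_D$ and the second exchanges them, so both act as zero. Hence $\nu_1$ and $\nu_2$ lie in the nilpotent ideal $I$ of (F3). Since $sIs=I$, we have $\nu^n\in I^n+I^ns$, which vanishes for large $n$.

We can now take $\beta=m^{-1}(e+\nu+\nu^2+\cdots)\alpha^t$.
\end{proof}

\section{The symmetric square of $V$}

\subsection{Cycles on $\cK\times_P\cK$}

We write $\rho$ for the exchange of factors in any fibre square.

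\begin{lem}\label{small}
The space $\CH(\cK\times_P\cK)^\rho$ has finite dimension.
\end{lem}

\begin{proof}
Call a scheme $Z$ \emph{small} if $\CH(Z)$ has finite dimension and $\CH(Z)\otimes\CH(Z')\to\CH(Z\times Z')$ is surjective for all $Z'$. This property passes to open subsets, products, projective bundles and images under proper surjections. A scheme with a finite stratification by small schemes is small. Rational curves and smooth projective rational surfaces, such as $\cE$, are small.

Projection from a base point embeds $\Pi_U$ as an open subset of $U\times\PP^1$. So $R_U$ is open in $\cE\times\PP^1$. The fibre of $R$ over a cusp is a product of unions of rational curves, with finitely many points replaced by quadrics. Hence $R$ is small.

A point of $\cK\times_P\cK$ is a triple $(D,r,r')$ with $\xi(r),\xi(r')\in\ell_D$. We use three strata, each stable under $\rho$.

On the first, $\xi(r)\neq\xi(r')$. These two points determine $D$. The stratum is therefore open in $R\times R$, and is small.

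On the second, $\xi(r)=\xi(r')$ lies over a cusp $t$. This stratum is open in a $\PP^1$-bundle over the part of $R\times_\Pi R$ above the cusps. Away from the nodes of the three singular conics, that part is $\Pi_t\times\cE_t\times\cE_t$. Over such a node it is the square of a union of rational curves and quadrics. So the second stratum is small.

On the third, $\xi(r)=\xi(r')$ lies over $U$. Its quotient by $\rho$ is open in a $\PP^1$-bundle over an open subset of $\PP^1\times\Sym^2_U\cE_U$. Addition makes the relative symmetric square $\Sym^2_U\cE_U$ a projective bundle over $\cE_U$. So the quotient is small.

Taking $\rho$-invariants in the localization sequences proves the lemma.
\end{proof}

\subsection{The rank of $V$}

\begin{thm}\label{rank}
We have $\Sym^2V\cong\LL^3$ and $\Sym^3V=0$. Both statements hold over any subfield of $\CC$ over which $\cE$ and its finite group of sections are defined.
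\end{thm}

\begin{proof}
Put $Z=\cA\times_P\cA$. Let $G$ be the group of automorphisms of $Z$ generated by the four inversions, $s\times1$, $1\times s$ and $\rho$. Let $\psi$ be the character that is $1$ on $\rho$ and $-1$ on the other generators. The eigenspace $\CH(Z)^\psi$ consists of the classes fixed by $e\otimes e$ and by $\rho$. By Proposition \ref{summand} and section \ref{relative}, the map
\[
\alpha\otimes\alpha:\CH(Z)^\psi\longrightarrow\CH(\cK\times_P\cK)^\rho
\]
is injective. So $\CH(Z)^\psi$ has finite dimension, by Lemma \ref{small}.

The decomposition (\ref{Z}) gives an exact sequence
\[
\CH(Z_1\cap Z_2)\longrightarrow\CH(Z_1)\oplus\CH(Z_2)\longrightarrow\CH(Z)\longrightarrow0.
\]
The stabilizer $G_1$ of $Z_1$ has index 2 in $G$, and is generated by the inversions, $s\times s$ and $\rho$. The sequence is equivariant once the action on its first term is twisted by the nontrivial character of $G/G_1$.

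Take $\psi$-parts. The first term then consists of classes that are negated by each inversion and \emph{fixed} by $s\times1$ and $1\times s$. Now $Z_1\cap Z_2$ is the fourth fibre power of $\cE_U$ over $U$. So these classes lie in the Chow group of the relative motive
\[
\Sym^2h^1(\cE_U/U)\otimes\Sym^2h^1(\cE_U/U)\cong\LL^2,
\]
which is $\CH(U)=\QQ$. Hence the middle term also has finite dimension. That term is the $\psi$-eigenspace of $G_1$ on $\CH(Z_1)$.

Regrouping the four elliptic curves identifies $Z_1$ with $Y_U\times Y_U$. Under this identification $s\times s$ exchanges the two copies of $Y_U$, and $\rho$ becomes $\rho\times\rho$. On $\Sym^2V$ the former acts as $1$, the latter as $(-1)^2=1$, and each inversion as $-1$. By Lemma \ref{basic}(1), the space $\CH(\Sym^2V)$ therefore injects into the eigenspace just considered.

By (F2), the motive $\Sym^2V$ is a sum of powers of $\LL$. Its cohomology is the line $\wedge^2H^3(V)$ in degree 6. So $\Sym^2V\cong\LL^3$ over $\CC$.

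Since $\eps^t=\eps$, the diagonal of $Y$ gives symmetric duality morphisms
\[
\eta:\LL^3\to V\otimes V,\qquad \eta':V\otimes V\to\LL^3.
\]
The composite $\eta'\eta$ is the Euler characteristic of $V$, which is $-2$. Thus $-\frac12\eta\eta'$ is a nonzero idempotent of $\Sym^2V\cong\LL^3$. It must equal the symmetrizer $p$ of $V\otimes V$:
\[
p=-\tfrac12\eta\eta'.
\]
This identity of cycles descends to the field of definition, and gives the first isomorphism there.

On $V^{\otimes3}$, the duality identities $(\eta'\otimes1)(1\otimes\eta)=1=(1\otimes\eta')(\eta\otimes1)$ now give
\[
p_{12}\,p_{23}\,p_{12}=\tfrac14\,p_{12}.
\]
Both $p_{12}$ and $p_{23}$ are the identity on $\Sym^3V$. Hence $\Sym^3V=0$.
\end{proof}

\section{The threefold $\XT$}

\subsection{Definition of $\XT$}

Indices are now taken in $\ZZ/5$. Let $M(x)$ be the symmetric $5\times5$ matrix with zero diagonal and
\[
M(x)_{i+1,i+4}=x_i,\qquad M(x)_{i+2,i+3}=-x_i.
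\]
Let $F\subset\PP^4$ be the quintic $\det M(x)=0$, and let $X\subset\PP^4\times\PP^4$ be given by $M(x)z=0$. Then $X$ is birational to $F$ and has 60 nodes, and $\XT$ is its blowup at the nodes. The group scheme $\mu_5$ acts on $F$ by $x_i\mapsto\zeta^ix_i$.

We take the following facts from \cite{Lee}.

\begin{itemize}
\item[(L1)] The quintic $F$ is swept out by Horrocks-Mumford surfaces, the general one being a smooth abelian surface (Proposition 3.4). As part of the Heisenberg group, $\mu_5$ acts on such a surface by translations \cite{HM}.

\item[(L2)] The threefold $\XT$ has good reduction away from 2 and 5. It has $h^{1,0}=h^{2,0}=0$, $h^{3,0}=1$, $b_2=72$ and $b_3=6$ (sections 4.2, 4.3 and 5.4).

\item[(L3)] Let $E_1$ be the elliptic curve
\[
\sqrt{-1}\,z_i^2+z_{i+1}z_{i+4}+z_{i+2}z_{i+3}=0\qquad(i\in\ZZ/5),
\]
and let $E$ be the union of $E_1$ and its conjugate. A surface in $\XT$, defined over $\QQ$ and birationally ruled over $E$, induces an injection $H^1(E)(-1)\to H^3(\XT)$ (Steps 1 and 2 of the proof of Theorem 5.3).

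\item[(L4)] For $p\equiv1\pmod{20}$, every Frobenius eigenvalue on $H^2(\XT)$ equals $p$ (Proposition 5.2). The trace on $H^2(\XT)$ is $12p$ for $p=59,67,83$, is $20p$ for $p=71$, and is $24p$ for $p=89,97,113$ (Appendix B).
\end{itemize}

We do not use Lee's comparison of traces on $H^3$ with the coefficients of $f$.

\subsection{The correspondence with $Y$}

On the moduli space $M_{0,5}$ of five distinct points of $\PP^1$, consider the function
\[
\pi(\lambda)=\prod_i\frac{\lambda_i-\lambda_{i+1}}{\lambda_i-\lambda_{i+2}}.
\]
For $\lambda=(\infty,0,u,v,1)$, the equation $\pi(\lambda)=t$ reads
\[
u(u-v)(1-v)+t\,v(u-1)=0.
\]
This is Beauville's pencil of type $(5,5,1,1)$ \cite{Be}. From now on $\cE$ is the corresponding surface over $\QQ$, with the zero section coming from a rational base point.

The cyclic shift of the $\lambda_i$ preserves $\pi$ and has order 5, so it is translation by a section defined over $\QQ$. It permutes cyclically the five components over $0$ and the five over $\infty$. The resulting map from $\PP^1$ to $X_1(5)$ is an isomorphism, because the $j$-invariant has degree 12 on both curves. Thus $Y$ is the Kuga-Sato threefold of $\Gamma_1(5)$ over $\QQ$. By Lemma \ref{basic}(2) and \cite{De}, the space $H^3(V)$ has Hodge type $(3,0)+(0,3)$, and its $l$-adic realization is the Galois representation of $f$.

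\begin{prop}\label{map}
There is a dominant rational map $Y\dashrightarrow F/\mu_5$ of degree $2$, defined over $\QQ$.
\end{prop}

\begin{proof}
Consider symmetric $5\times5$ matrices $m$ with zero diagonal and no other zero entry. Let $T$ be the torus of such matrices modulo the rescalings $m_{ij}\mapsto d\,d_id_jm_{ij}$. Put
\[
r_i=-m_{i+2,i+3}/m_{i+1,i+4}.
\]
The product $\prod r_i$ is a function on $T$, and $m$ has the form $M(x)$ exactly when every $r_i$ is 1.

Rescaling multiplies $r_i$ by $d_{i+2}d_{i+3}/(d_{i+1}d_{i+4})$. These five factors are all 1 if and only if the ratios $d_{i+1}/d_i$ are all equal, that is, $d_i=d_0\zeta^i$ with $\zeta^5=1$. By a dimension count, the factors therefore range over all 5-tuples with product 1. The rescalings $d_i=\zeta^i$ give the action of $\mu_5$ on $x$. Hence $x\mapsto M(x)$ identifies the quotient of $\{\prod x_i\neq0\}\subset\PP^4$ by $\mu_5$ with the hypersurface $\prod r_i=1$ in $T$. Its rank 4 locus is a dense open subset of $F/\mu_5$.

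Over $\CC$, a point of $T$ of rank 4 is the Gram matrix of five points that lie on a smooth quadric surface and span $\PP^3$. The points are unique up to automorphisms of the quadric $\PP^1\times\PP^1$. So we may write
\[
m_{ij}=(\lambda_i-\lambda_j)(\kappa_i-\kappa_j)
\]
for a unique unordered pair of distinct points $\lambda,\kappa\in M_{0,5}$, and every such pair occurs. The condition $\prod r_i=1$ becomes $\pi(\lambda)\pi(\kappa)=-1$.

Setting $\kappa_i=\lambda'_{2i}$ gives $\pi(\kappa)=-1/\pi(\lambda')$. The condition is then $\pi(\lambda)=\pi(\lambda')$, which is the equation of $Y$. The required map is
\[
(\lambda,\lambda')\longmapsto\bigl((\lambda_i-\lambda_j)(\lambda'_{2i}-\lambda'_{2j})\bigr)_{i,j}.\qedhere
\]
\end{proof}

Choose a dense open subset of $F/\mu_5$ over which both $Y$ and $\XT$ give finite \'etale covers. Let $\Gamma\subset Y\times\XT$ be the closure of the fibre product of these covers. It defines a morphism $\Gamma:V\to h(\XT)$ over $\QQ$.

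\section{Proof that the motive of $\XT$ is modular}

\subsection{Proof of the main theorem}

Let $A$ be the motive of
\[
\Spec\bigl(\QQ^{12}\times\QQ(\zeta_4)^6\times\QQ(\zeta_5)^2\times\QQ(\zeta_{20})^5\bigr),
\]
where $\zeta_n$ is a primitive $n$th root of unity.

\begin{thm}\label{main}
There is an isomorphism of Chow motives over $\QQ$
\[
h(\XT)\cong \mathbf{1}\oplus (A\otimes\LL)\oplus V\oplus (h^1(E)\otimes\LL)\oplus (A\otimes\LL^2)\oplus\LL^3,
\]
in which the motive $V$ of $f$ is embedded by $\Gamma$. Moreover $\Sym^2V\cong\LL^3$ and $\Sym^3V=0$. In particular, $h(\XT)$ is finite-dimensional.
\end{thm}

\begin{proof}
The statements on symmetric powers are Theorem \ref{rank}. We prove the decomposition in three steps.

\begin{step1}
Over $\CC$, the motive $h(\XT)$ is finite-dimensional, and $\Gamma$ maps $H^3(V,\CC)$ isomorphically onto $H^{3,0}(\XT)\oplus H^{0,3}(\XT)$.
\end{step1}

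The correspondence $\Gamma$ sends a general point of $Y$ to the sum of the points in a $\mu_5$-orbit, and every general orbit occurs. Torsion translations act trivially on the rational Chow group of zero-cycles of an abelian surface. By (L1) and the birational invariance of $\CH_0$, the five points of a general orbit have the same class on $\XT$. So $\CH_0(Y)\to\CH_0(\XT)$ is surjective.

By Lemma \ref{basic}(3), adjoining the class of a point gives a morphism $V\oplus\LL^3\to h(\XT)$ that is surjective on zero-cycles. Its source is finite-dimensional. Lemma \ref{BS} gives both claims, since $h^{3,0}(\XT)=1$ and $\dim H^3(V)=2$.

\begin{step2}
The Artin motive of the Galois module ${\rm NS}(\XT_{\overline\QQ})\otimes\QQ$ is $A$.
\end{step2}

Since $h^{2,0}=0$, this module realizes to $H^2(\XT,\QQ_l)(1)$. The Galois action has finite image. By (L4) and Chebotarev's theorem, it factors through $(\ZZ/20)^*$. The seven primes in (L4) represent the seven nontrivial elements of this group. So the character is
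\[
\begin{array}{c|cccccccc}
p \bmod 20&1&3&7&9&11&13&17&19\\ \hline
\text{trace}&72&12&12&24&20&24&24&12
\end{array}
\]
and this is the character of $A$.

\begin{step3}
The decomposition holds over $\QQ$.
\end{step3}

Let $N$ be the direct sum in the statement. It is finite-dimensional, and $N^\vee\otimes\LL^3\cong N$. Fix an ample class $H$ over $\QQ$. We define $\varphi:N\to h(\XT)$ on the six summands, in order, by the fundamental class, the divisor classes, $\Gamma$, the surface of (L3), the products of divisor classes with $H$, and $H^3$.

By (L2), Step 2 and the hard Lefschetz theorem, $\varphi$ is bijective on cohomology outside degree 3. In degree 3, the image of $H^1(E)(-1)$ has dimension 4 and type $(2,1)+(1,2)$. Since $b_3=6$, Step 1 shows that $\varphi$ is bijective there too.

The transpose $\varphi^t:h(\XT)\to N$ is then also bijective on cohomology. By (F1), the composite $\varphi^t\varphi$ is invertible, so $h(\XT)\cong N\oplus N'$ for a motive $N'$ with no cohomology. Over $\CC$ the motive $N'$ is finite-dimensional by Step 1, and hence zero. Its projector therefore vanishes over $\QQ$.
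\end{proof}

\subsection{Consequences}

\begin{cor}
For every prime $l$, the representation $H^3(\XT_{\overline\QQ},\QQ_l)$ is the direct sum of the representation of $f$ and $H^1(E_{\overline\QQ},\QQ_l)(-1)$. For every $p\neq2,5$, the trace of Frobenius on $H^2$ is $p$ times the entry in the table above, as conjectured in \cite[Conjecture 5.1]{Lee}.
\end{cor}

\begin{proof}
Take $l$-adic realizations in Theorem \ref{main}.
\end{proof}

The first part of the next corollary is Voisin's conjecture \cite{Vo} for $\XT$. The second contains the conjectures of Beilinson and Parshin for its reductions.

\begin{cor}\leavevmode
\begin{enumerate}
\item If $a,a'\in\CH_0(\XT_\CC)$ have degree zero, then $a\times a'=-a'\times a$ on $\XT\times\XT$.
\item Let $\FF_q$ have characteristic different from $2$ and $5$. Then rational and numerical equivalence agree on $\XT_{\FF_q}$, with rational coefficients. Also $K_n(\XT_{\FF_q})\otimes\QQ=0$ for all $n>0$.
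\end{enumerate}
\end{cor}

\begin{proof}
In (1), both cycles lie in $\CH^3(V)$. So $a\times a'+a'\times a$ lies in $\CH^6(\Sym^2V)=\CH^6(\LL^3)=0$.

For (2) we use the argument of Soul\'e, Geisser and Kahn; see \cite{Ka}. Specializing the projectors of Theorem \ref{main} writes $h(\XT_{\FF_q})$ as a sum of twisted Artin motives and a finite-dimensional motive $h^3$ with cohomology $H^3$. By (F1), Frobenius on $h^3$ is killed by a polynomial whose roots have absolute value $q^{3/2}$. But it acts by $q^j$ on rational motivic cohomology of weight $j$. So $h^3$ has no rational motivic cohomology. The claims reduce to the case of Artin motives, where they follow from the finiteness of the higher $K$-groups of finite fields.
\end{proof}

Finally, these results cannot be obtained by writing $h(\XT)$ in terms of curves.

\begin{prop}
The motives $V_\CC$ and $h(\XT_\CC)$ are not of abelian type.
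\end{prop}

\begin{proof}
Suppose that $V_\CC$ lies in the rigid tensor category generated by an abelian variety $B$. After specializing, we may assume that this holds over a number field. Let $\mathfrak g$ be the Lie algebra of the algebraic monodromy group of $H^3(V,\QQ_l)$. As a Galois module, $\mathfrak g$ is then a subquotient of ${\rm End}\,H^1(B,\QQ_l)$. Its Hodge-Tate weights thus lie in $\{-1,0,1\}$.

However, $f$ has prime level and trivial character, so it has no complex multiplication. By Ribet \cite{Ri}, we have $\mathfrak g={\rm End}\,H^3(V,\QQ_l)$. This has 3 as a Hodge-Tate weight, a contradiction.
\end{proof}

Our proof uses the fact that the two elliptic surfaces defining $Y$ are the same. It does not settle the following.

\begin{question}
Is the motive of a resolution of every Horrocks-Mumford quintic finite-dimensional?
\end{question}

\end{document}
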